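\documentclass[11pt,english,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\s}{\mathfrak{S}_n}
\newcommand{\A}{\mathfrak{A}_n}
\newcommand{\g}{\mathbf{g}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{Two random permutations shuffle $n$ cards in order $n\log n$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Draw two uniform permutations of $\{1,\dots,n\}$ and keep them fixed. We prove that, with probability tending to one, a random product of $Cn\log n$ factors, each equal to one of them or to the identity, is uniform on the group they generate up to a relative error $o(1)$. The mixing time and the diameter of the Cayley graph are therefore of order $n\log n$, which matches the counting lower bound. The bounds of Helfgott, Seress and Zuk were $n^3$ and $n^2$, up to logarithmic factors. We obtain this by showing that the spectral gap in every irreducible representation of dimension $d$ is at least $c\log d/\log n!$. The result extends to a bounded number of conjugation invariant permutations with few fixed points.
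\end{abstract}

\section{Introduction and main results}

Let $\s$ and $\A$ be the symmetric and alternating groups on $[n]=\{1,\dots,n\}$, and let $\#_k\,\sigma$ count the $k$-cycles of $\sigma$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. Throughout, $a$ and $b$ are independent uniform elements of $\s$, and $\Gamma=\langle a,b\rangle$.

\paragraph*{}
Dixon \cite{Dix} proved that w.h.p.\ $\Gamma$ contains $\A$. One then asks how many factors are needed to reach every element of $\Gamma$, and how many are needed for a random product to be uniform; see \cite[Problem 8.11]{SC}. Counting words shows that both numbers are at least of order $n\log n$. After the work of Babai and Hetyei \cite{BHe}, Babai and Hayes \cite{BHa} and Schlage-Puchta \cite{SP}, the best published upper bounds are the following.

\begin{theorem}\cite[Theorems 1.1 and 1.2]{HSZ}\label{thm:HSZ}
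W.h.p., the Cayley graph of $\Gamma$ with respect to $\{a^{\pm1},b^{\pm1}\}$ has diameter at most $n^2(\log n)^{O(1)}$, and the lazy random walk on it has mixing time at most $n^3(\log n)^{O(1)}$.
\end{theorem}

We show that the counting bound gives the true order of both quantities.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a sequence $\varepsilon_n\to0$ such that the following holds w.h.p. For every probability measure $\nu$ on $\Gamma$ that gives mass at least $1/8$ to each of $1$, $a$ and $b$, and every $L\ge Cn\log n$,
\[
\max_{x\in\Gamma}\big|\,|\Gamma|\,\nu^{*L}(x)-1\big|\le\varepsilon_n .
\]
In particular, the diameter and the mixing time in Theorem~\ref{thm:HSZ} are $\Theta(n\log n)$, and every element of $\Gamma$ is a product of at most $Cn\log n+1$ factors equal to $a$ or $b$.
\end{theorem}

Bounds of this order were known for specially constructed generating sets of bounded size: see \cite{BKL} for the diameter, and the expanders of Kassabov \cite{Kas} for the mixing time. Theorem~\ref{thm:main} says that almost every pair achieves them.

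The theorem follows from a spectral estimate. For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding irreducible representation, taken real and orthogonal, and let $d_\lambda$ be its dimension. For a pair $\g=(g_1,g_2)$ of permutations, put
\[
\mu_\g=\tfrac12\delta_1+\tfrac18\big(\delta_{g_1}+\delta_{g_1^{-1}}+\delta_{g_2}+\delta_{g_2^{-1}}\big).
\]
We write $M_\g$ for the associated averaging operator in any representation, and $\gamma_\lambda(\g)=1-\|M_\g\|_{V_\lambda}$ for the spectral gap in $V_\lambda$.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c>0$ such that w.h.p., for all partitions $\lambda$ of $n$,
\[
\gamma_\lambda(a,b)\ge c\,\frac{\log d_\lambda}{n\log n}.
\]
\end{theorem}

A constant gap for two random permutations was known at the other end of the range of dimensions. Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST} proved it for the action on $k$-tuples with $k$ fixed. Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} found its optimal value, and Cassidy \cite{Cas} reached $k\le n^{1/20-\varepsilon}$. We use Cassidy's theorem as an input. Theorem~\ref{thm:gap} gives a constant gap as soon as $d_\lambda\ge (n!)^{\delta}$. That case is proved first, from the expansion of all sets that are not too large.

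\begin{proposition}\label{prop:sse}
For every $\delta\in(0,1)$ there is $\varepsilon>0$ such that w.h.p.\ every $F\subset\s$ with $|F|\le (n!)^{1-\delta}$ satisfies
$\max(|aF\setminus F|,|bF\setminus F|)\ge\varepsilon|F|$.
\end{proposition}

One motivation comes from the work of Kammoun and Ma\"ida \cite{KM}. They showed that a product of independent conjugation invariant permutations, with few fixed points and few $2$-cycles, has asymptotically the same small cycles as a uniform permutation. There, each factor is drawn afresh. Here the factors are drawn once and then reused, and the conclusion concerns the whole law of the product given the factors. Our results extend to invariant laws in the following form.

\begin{corollary}\label{cor:inv}
Fix $\delta\in(0,1]$ and $m\ge2\lfloor2/\delta\rfloor+2$. Let $\sigma^1_n,\dots,\sigma^m_n$ be independent conjugation invariant elements of $\s$, with $\#_1\,\sigma^\ell_n\le n^{1-\delta}$ w.h.p.\ for each $\ell$. Then w.h.p.\ they generate a group $\Gamma'\supset\A$. Moreover, the estimate of Theorem~\ref{thm:main} holds on $\Gamma'$, with $C=C(m,\delta)$, for every $\nu$ giving mass at least $1/(4m)$ to the identity and to each $\sigma_n^\ell$.
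\end{corollary}

For instance, ten invariant permutations satisfying the fixed point hypothesis $H_3$ of \cite{KM} are enough.

The proof has two steps. For Proposition~\ref{prop:sse}, we run the same word on $(a,b)$ and on several pairs $(a,bz)$, where $z$ has small support and commutes with $a$. The relative positions of these walks record their past, as the lamps do in a lamplighter walk \cite{KV}, and this forces one of the pairs to expand. The multiplicity argument of Sarnak and Xue \cite{SX}, as used by Bourgain and Gamburd \cite{BG}, then gives the gap in large dimension. In the second step we take a top eigenvector in an arbitrary $V_\lambda$, and show that its tensor power of order $n\log n/\log d_\lambda$ has a positive part of its mass in large dimension. This exponent also appears in Sellke's theorem \cite{Sel} on tensor powers of whole representations. Here it has to be obtained for one given vector.

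\section{Proof of results}

We first explain why Theorem~\ref{thm:gap} implies Theorem~\ref{thm:main}. Liebeck and Shalev \cite{LiS} proved that for every fixed $t>0$,
\begin{equation}\label{eq:zeta}
\sum_{\lambda:\,d_\lambda>1}d_\lambda^{-t}\xrightarrow[n\to\infty]{}0 .
\end{equation}
Suppose that $g_1,\dots,g_m\in\s$ satisfy, for all $\lambda$ and all unit vectors $v\in V_\lambda$,
\begin{equation}\label{eq:kazhdan}
\max_i\|g_iv-v\|^2\ge c\,\frac{\log d_\lambda}{n\log n}.
\end{equation}
Let $\nu$ be a probability measure on $\langle g_1,\dots,g_m\rangle$ with mass at least $w$ at $1$ and at each $g_i$, and let $\hat\nu(\lambda)$ be its averaging operator on $V_\lambda$. For a unit vector $v$,
\[
\|\hat\nu(\lambda)v\|^2=1-\tfrac12\sum_{x,y}\nu(x)\nu(y)\|xv-yv\|^2\le1-w^2\max_i\|g_iv-v\|^2 .
\]
Hence $\|\hat\nu(\lambda)\|^L\le d_\lambda^{-3}$ for $L\ge6n\log n/(cw^2)$. By Fourier inversion and \eqref{eq:zeta},
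\[
\max_{x\in\s}\big|n!\,\nu^{*L}(x)-1-\sgn(x)\hat\nu(\sgn)^L\big|\le\sum_{d_\lambda>1}d_\lambda^{-1}\to0 .
\]
If all the $g_i$ are even, then $\hat\nu(\sgn)=1$. Otherwise $\hat\nu(\sgn)^2\le1-4w^2$. In both cases the generated group contains $\A$, and $\nu^{*L}$ is uniform on it up to a relative error $o(1)$.

Theorem~\ref{thm:gap} gives \eqref{eq:kazhdan} for $(a,b)$, by formula \eqref{eq:energy} below. The last sentence of Theorem~\ref{thm:main} follows by taking for $\nu$ either $\mu_{(a,b)}$ or the uniform measure on $\{1,a,b\}$; the lower bounds are recalled in Section~\ref{sec:disc}. From now on, $n$ is large in terms of all fixed parameters.

\subsection{Preliminary results}

We use the following notation.
\begin{itemize}
\item In any orthogonal representation we have $0\le M_\g\le1$. The \emph{energy} of a vector is
\begin{equation}\label{eq:energy}
\En_\g(v)=\langle v,(1-M_\g)v\rangle=\tfrac18\sum_{i=1}^2\|g_iv-v\|^2 .
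\end{equation}
Thus $\gamma_\lambda(\g)$ is the least energy of a unit vector of $V_\lambda$.
\item If $\s$ acts on a finite set $\Omega$ and $\emptyset\ne F\subset\Omega$, we put $h_\g(F)=\max_i|g_iF\setminus F|/|F|$. Then $\En_\g(\mathbf 1_F)\le\frac12h_\g(F)|F|$. The quantity $|gF\setminus F|$ is subadditive in $g$ and unchanged under $g\mapsto g^{-1}$.
\item $[n]_k$ is the set of $k$-tuples of distinct elements of $[n]$, and $(n)_k$ is its size. A pair $\g$ is \emph{good} if, for all $k\le n^{1/21}$, the norm of $M_\g$ on the mean zero functions on $[n]_k$ is at most $0.95$.
\item We put $L_k=\lceil400k\log n\rceil$. If $\g$ is good, $k\le n^{1/21}$ and $u$ has law $\mu_\g^{*L_k}$, then
\begin{equation}\label{eq:tuples}
\big|(n)_k\,\p(uy=y')-1\big|\le n^k(0.95)^{L_k}\le n^{-10}\qquad\text{for all }y,y'\in[n]_k .
\end{equation}
The same holds for $u^{-1}$, which has the same law as $u$.
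\end{itemize}

\begin{lemma}\label{lem:good}
W.h.p.\ both $(a,b)$ and $(a,bab^{-1})$ are good.
\end{lemma}

\begin{proof}
The strong convergence theorem of Cassidy \cite{Cas} states the following. Fix $\alpha<1/20$ and an element $P$ of the group algebra of the free group on $x,y$. Consider the norm of $P(a,b)$ on the orthogonal complement of the $\s$-invariant vectors in $(\mathbb C^n)^{\otimes k}$. Uniformly in $k\le n^\alpha$, this norm converges in probability to the norm of $P$ in the regular representation of the free group.

Apply this to $M_{(x,y)}$ and $M_{(x,yxy^{-1})}$. Each of the two pairs freely generates a free group, so both limits equal $\frac12+\frac{\sqrt3}4<0.95$ by Kesten's theorem \cite{Kes}. Finally, $\ell^2([n]_k)$ is a subrepresentation of $(\mathbb C^n)^{\otimes k}$.
\end{proof}

The next lemma lets us transfer estimates from random words to vectors of small energy.

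\begin{lemma}\label{lem:dom}
Let $U$ be a random orthogonal operator, $X\ge0$ a symmetric operator, and $v=\E(U)w$. Then $\langle v,Xv\rangle\le\|w\|^2\,\|\E(U^{-1}XU)\|$.
\end{lemma}

\begin{proof}
By convexity, $\|X^{1/2}\E(U)w\|^2\le\E\|X^{1/2}Uw\|^2=\langle w,\E(U^{-1}XU)w\rangle$.
\end{proof}

\begin{lemma}\label{lem:rare}
Let $F,B\subset\Omega$, with $h_\g(F)\le\eta\le1/4$. Let $u$ have law $\mu_\g^{*L}$, and suppose that $\p(uy\in B)\le p$ for every $y\in\Omega$. Then
\[
|F\cap B|/|F|\le\sqrt\eta+2p\,e^{4\sqrt\eta L}.
\]
\end{lemma}

\begin{proof}
Let $f=\mathbf 1_F/\sqrt{|F|}$, and let $v$ be its projection on the spectral subspace of $M_\g$ for $[1-\sqrt\eta,1]$. Since $\En_\g(f)\le\eta/2$, we have $\|f-v\|^2\le\sqrt\eta/2$. Also $v=M_\g^Lw$ with $\|w\|^2\le(1-\sqrt\eta)^{-2L}\le e^{4\sqrt\eta L}$. Lemma~\ref{lem:dom}, with $X$ the multiplication by $\mathbf 1_B$, gives $\|\mathbf 1_Bv\|^2\le p\|w\|^2$. We conclude with $\|\mathbf 1_Bf\|^2\le2\|f-v\|^2+2\|\mathbf 1_Bv\|^2$.
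\end{proof}

The following lemma is the usual combination of Cheeger's inequality with the multiplicity argument.

\begin{lemma}\label{lem:top}
Fix $\delta,\varepsilon\in(0,1)$. Suppose that $h_\g(F)\ge\varepsilon$ for all nonempty $F\subset\s$ with $|F|\le (n!)^{1-\delta}$. Then $\gamma_\lambda(\g)\ge1-e^{-\delta\varepsilon^2/64}$ whenever $d_\lambda\ge (n!)^{3\delta}$.
\end{lemma}

\begin{proof}
Put $K=(n!)^{1-\delta}$ and $c_1=\varepsilon^2/16$. Let $f$ be a probability measure on $\s$, and let $w=(f-1/K)_+$. Its support has at most $K$ points. Applying the hypothesis to the level sets of $w^2$, and then the Cauchy--Schwarz inequality, we get
\[
2\varepsilon\|w\|^2\le\sum_i\|g_i(w^2)-w^2\|_1\le2\|w\|\sum_i\|g_iw-w\|\le8\|w\|\,\En_\g(w)^{1/2}.
\]
Therefore $\En_\g(f)\ge\En_\g(w)\ge c_1\|w\|^2\ge c_1(\|f\|^2-2/K)$. Since $\|M_\g f\|^2\le\|f\|^2-\En_\g(f)$, iteration yields $\|\mu_\g^{*L}\|^2\le(1-c_1)^L+2/K$.

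Take $L=\lceil c_1^{-1}\log n!\rceil$. Plancherel's formula gives
\[
d_\lambda\big(1-\gamma_\lambda(\g)\big)^{2L}\le n!\,\|\mu_\g^{*L}\|^2\le3(n!)^{\delta}.
\]
If $d_\lambda\ge (n!)^{3\delta}$, then $(1-\gamma_\lambda(\g))^{2L}\le (n!)^{-\delta}$, and the claim follows from $L\le2c_1^{-1}\log n!$.
\end{proof}

We also need a way to detect large dimension by looking at one point of $[n]$.
\begin{itemize}
\item For $p\in[n]$, let $J_p=\sum_{q\ne p}(p\,q)$ be the Jucys--Murphy element. It satisfies $uJ_pu^{-1}=J_{u(p)}$. Its eigenvalues on $V_\lambda$ are the contents $j-i$ of the corners $(i,j)$ of $\lambda$, with multiplicities $d_{\lambda\setminus(i,j)}$; see \cite{OV}.
\item Let $\Pi_p^t$ be the projection on the eigenspace of $J_p$ for the eigenvalue $t$, and let $\kappa_\lambda(t)=\tr(\Pi_p^t)/d_\lambda$. This is a probability measure in $t$. By Schur's lemma,
\begin{equation}\label{eq:schur}
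\frac1n\sum_{p}\Pi_p^t=\kappa_\lambda(t)\,\mathrm{Id}\quad\text{on }V_\lambda .
\end{equation}
\item For $|t|\le n-1$, put
\[
\theta(t)=\frac{t^2-(n-1)}{(n-1)(n-2)},\qquad \omega(t)=-\log\max\big(|\theta(t)|,1/n\big)\in[0,\log n].
\]
We have $J_p^2=(n-1)+\sum(p\,q)(p\,q')$, where the sum runs over distinct $q,q'\ne p$. The terms of this sum are conjugate under the stabilizer of $p$, which commutes with $\Pi_p^t$. Hence each of them satisfies
\begin{equation}\label{eq:three}
\frac1{d_\lambda}\tr\big(\Pi_p^t\,(p\,q)(p\,q')\big)=\kappa_\lambda(t)\,\theta(t).
\end{equation}
\end{itemize}

\begin{lemma}\label{lem:content}
Let $\lambda$ be a partition of $n$.
\begin{itemize}
\item[(i)] $\sum_t\kappa_\lambda(t)\,\omega(t)\ge\log d_\lambda/(3n)$.
\item[(ii)] If $\kappa_\lambda([-n^{3/4},n^{3/4}])\ge1/16$, then $d_\lambda\ge (n!)^{1/200}$.
\end{itemize}
\end{lemma}

\begin{proof}
The hook walk of Greene, Nijenhuis and Wilf \cite{GNW} couples a uniform box $(i,j)$ of $\lambda$ with a corner $(i',j')$, in such a way that $i'\ge i$, $j'\ge j$, and $t=j'-i'$ has law $\kappa_\lambda$.

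(i) Give a row or column of length $m$ the weight $m(m-1)/(n(n-1))$. These weights sum to at most $1$, because two distinct boxes share at most one row or column. Assign each box $(i,j)$ to the longer of its row and its column, choosing the row in case of a tie. Let $m\ge2$ be the length of that line, and let $\pi(i,j)$ be its weight. A standard tableau is determined by the map that sends each entry to the line assigned to its box, since entries increase along lines. Hence
\[
d_\lambda\prod_{(i,j)\in\lambda}\pi(i,j)\le1 .
\]
In the coupling we have $i',j'\le m$, so $|t|\le m-1$ and
\[
-\frac1{n-2}\le\theta(t)\le\frac{(m-1)(m-2)}{(n-1)(n-2)}\le\pi(i,j).
\]
As $\pi(i,j)\ge n^{-2}$, this gives $\max(|\theta(t)|,1/n)\le\pi(i,j)^{1/3}$. Taking logarithms and expectations proves (i).

(ii) If $\max(i,j)>n^{4/5}$, then $\max(i',j')>n^{4/5}$. Since $i'j'\le n$, this forces $|t|>n^{3/4}$. So at least $n/16$ boxes lie in the square $i,j\le n^{4/5}$. At most $n^{1/10}$ rows and $n^{1/10}$ columns are longer than $n^{9/10}$, and they contain at most $2n^{9/10}$ boxes of this square. Thus at least $n/17$ boxes have hook length at most $2n^{9/10}$. All hook lengths are at most $n$, so the hook length formula gives
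\[
d_\lambda\ge\frac{n!}{n^n}\Big(\frac{n^{1/10}}2\Big)^{n/17}\ge (n!)^{1/200}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sse}}

Fix $\delta\in(0,1)$ and set
\[
r=\lceil2/\delta\rceil,\qquad\alpha=\frac{\delta^3}{10^4r},\qquad\eta=\Big(\frac{\alpha}{10^5}\Big)^2,\qquad\varepsilon=\frac{\eta}{3(r+1)} .
\]
Call a pair $\g$ \emph{slow} if some nonempty $F\subset\s$ with $|F|\le (n!)^{1-\delta}$ has $h_\g(F)<\varepsilon$. The next lemma is deterministic: in it, $a$ and $b$ are arbitrary.

\begin{lemma}\label{lem:coupling}
Suppose that $(a,bab^{-1})$ is good, and let $n^{\alpha/2}\le\ell\le n^\alpha$. Let $z_1,\dots,z_r\in\s$ commute with $a$ and have pairwise disjoint supports $T_1,\dots,T_r$, with $\ell\le|T_j|\le2\ell$. Put $z_0=1$. Then the pairs $(a,bz_j)$, $0\le j\le r$, are not all slow.
\end{lemma}

\begin{proof}
Suppose that they are all slow, with sets $F_0,\dots,F_r$. Let $\s$ act diagonally by left multiplication on $\Omega=\s^{r+1}$, and put
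\[
\Phi=F_0\times\dots\times F_r,\qquad\g=(a,bab^{-1}),\qquad\beta(x_0,\dots,x_r)=(bz_0x_0,\dots,bz_rx_r).
\]
The map $\beta$ is a bijection of $\Omega$. Since $bab^{-1}=(bz_j)a(bz_j)^{-1}$ for every $j$, we have
\begin{equation}\label{eq:folner}
h_\g(\Phi)\le\eta,\qquad|\beta\Phi\setminus\Phi|\le\eta|\Phi| .
\end{equation}

\emph{Relative positions.} For $x\in\Omega$ and $1\le j\le r$, let $R_j(x)=x_j^{-1}x_0$. We view $R(x)=(R_1(x),\dots,R_r(x))$ as a word of length $rn$ over the alphabet $[n]$. Its letter in position $(j,i)$ is $R_j(x)(i)$, and positions are ordered lexicographically. Clearly $R(ux)=R(x)$ for all $u\in\s$. On the other hand, with $\iota=x_0^{-1}$,
\begin{equation}\label{eq:change}
R_j(\beta x)(\iota p)=R_j(x)(\iota z_j^{-1}p)\qquad\text{for all }p\in[n].
\end{equation}
So $\beta$ changes only the letters in the positions $(j,\iota p)$ with $p\in T_j$.

Let $\R=R(\Phi)$. By the choice of $r$,
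\[
|\R|\le (n!)^{(r+1)(1-\delta)}\le n^{rn(1-\delta/2)} .
\]
For $W\in\R$ and a position, consider the words of $\R$ that agree with $W$ before this position, and the proportion of them that also agree with $W$ at this position. Call the position \emph{predictable in $W$} if this proportion is at least $n^{-1+\delta/4}$. Once the preceding letters are known, a predictable letter has at most $n^{1-\delta/4}$ possible values.

The product of these proportions over all positions is $1/|\R|$. Hence the number of unpredictable positions is at most
\[
rn\,\frac{1-\delta/2}{1-\delta/4}\le rn(1-\delta/4).
\]
We may therefore fix, for each $W\in\R$, an index $j(W)$ such that $(j(W),i)$ is predictable in $W$ for at least $\delta n/4$ values of $i$. Let $A(W)$ and $A'(W)$ consist of the $\lceil\delta n/9\rceil$ smallest and the $\lceil\delta n/9\rceil$ largest of these values. Then $\max A(W)<\min A'(W)$.

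For $x\in\Omega$ such that $W=R(\beta x)$ belongs to $\R$, put $j=j(W)$, $\iota=x_0^{-1}$, and
\[
P(x)=\{p\in T_j:\ \iota p\in A(W),\ \iota z_j^{-1}p\in A'(W)\}.
\]
Define
\[
B=\{x\in\Omega:\ R(\beta x)\in\R,\ |P(x)|\ge\delta^2\ell/100\}.
\]
We estimate $|\Phi\cap B|$ in two incompatible ways.

\medskip
\emph{Step 1: $|\Phi\cap B|\ge\frac34|\Phi|$.} Let
\[
B'=\{y\in\Omega:\ R(y)\in\R,\ |P(\beta^{-1}y)|<\delta^2\ell/100\}.
\]
Fix $y\in\Omega$, and let $u$ have law $\mu_\g^{*L_4}$. If $R(y)\notin\R$, then $uy\notin B'$. Otherwise consider $x=\beta^{-1}(uy)$. The word $W=R(\beta x)=R(y)$ does not depend on $u$, and $\iota=y_0^{-1}u^{-1}b$. By \eqref{eq:tuples}, the images under $\iota$ of any four distinct points form a uniform element of $[n]_4$, up to a relative error $n^{-10}$.

Now $|P(x)|$ is a sum of $|T_j|$ indicators, with mean at least $\delta^2\ell/81-o(1)$. The indicators of $p$ and $p'$ have covariance $O(1/n)$ unless $p'\in\{p,z_jp,z_j^{-1}p\}$. So the variance is $O(\ell)$, and Chebyshev's inequality gives
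\[
\p(uy\in B')=O(1/\ell)\le n^{-\alpha/3}.
\]
Our choice of $\eta$ ensures that $e^{4\sqrt\eta L_4}\le n^{\alpha/4}$. By Lemma~\ref{lem:rare} and \eqref{eq:folner}, $|\Phi\cap B'|\le|\Phi|/8$. If $x\in\Phi\setminus B$, then either $\beta x\notin\Phi$ or $\beta x\in\Phi\cap B'$. Hence $|\Phi\setminus B|\le(\eta+\frac18)|\Phi|\le\frac14|\Phi|$.

\medskip
\emph{Step 2: $|\Phi\cap B|\le\frac14|\Phi|$.} Let $T=T_1\cup\dots\cup T_r$ and $k=|T|\le2r\ell$. Fix $x\in\Omega$, write $R_j=R_j(x)$, and let $u$ have law $\mu_\g^{*L_k}$. By \eqref{eq:change}, the word $W=R(\beta ux)$, the set $P(ux)$ and the event $\{ux\in B\}$ depend on $u$ only through the restriction to $T$ of $\iota=x_0^{-1}u^{-1}$. By \eqref{eq:tuples}, each injection $T\to[n]$ occurs as this restriction with probability at most $4n^{-k}$. We count the injections for which $ux\in B$.

First specify the order in which the changed positions $(j,\iota p)$, $p\in T_j$, $1\le j\le r$, appear in the word. This is an ordering of $T$. Specify also the set $P=P(ux)\subset T$. There are at most $(2k)^k$ possibilities for these data.

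Then go through the points of $T$ in the specified order. At the point $p\in T_j$, choose $\iota p$ if it has not yet been chosen, and then choose $\iota z_j^{-1}p$ if it has not yet been chosen. There are $k$ choices in all, each with at most $n$ options.

Suppose that $p\in P$. Then $\iota p<\iota z_j^{-1}p$, so $z_j^{-1}p$ comes after $p$ in the order. Its image is therefore chosen at the step of $p$, and not earlier. At that moment, \eqref{eq:change} determines all the letters of $W$ before the position $(j,\iota p)$, because all earlier changed positions and their new letters are known. This position is predictable in $W$, and it carries the letter $R_j(\iota z_j^{-1}p)$. Since $R_j$ is a bijection, there are at most $n^{1-\delta/4}$ options for $\iota z_j^{-1}p$.

As $|P|\ge\delta^2\ell/100$ and $(2k)^k\le n^{3r\alpha\ell}$, we obtain
\[
\p(ux\in B)\le4\,n^{3r\alpha\ell}\,n^{-\delta^3\ell/400}\le n^{-\delta^3\ell/500}.
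\]
Moreover $L_k\le801r\ell\log n$, so $e^{4\sqrt\eta L_k}\le n^{\delta^3\ell/1000}$. Lemma~\ref{lem:rare} now gives $|\Phi\cap B|\le|\Phi|/4$, which contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sse}]
We must show that w.h.p.\ $(a,b)$ is not slow. By \cite{AT}, when $m=o(n)$, the vector $(\#_1\,a,\dots,\#_m\,a)$ is at total variation distance $o(1)$ from a vector of independent Poisson variables with means $1,\frac12,\dots,\frac1m$. Each interval $[2^i,2^{i+1})$ carries a total mean at least $1/2$, and the number of $i$ with $n^{\alpha/2}\le2^i\le n^\alpha$ tends to infinity. So w.h.p.\ there is an $\ell\in[n^{\alpha/2},n^\alpha]$ such that $a$ has $r$ cycles $c_1,\dots,c_r$ with lengths in $[\ell,2\ell]$. Condition on such an $a$, and fix these cycles. Every nontrivial power of $c_j$ commutes with $a$ and has the same support as $c_j$.

Suppose that $(a,b)$ is slow and that $(a,bab^{-1})$ is good. By Lemma~\ref{lem:coupling}, there is a $j$ such that $(a,bz)$ is slow for no $z\in\langle c_j\rangle\setminus\{1\}$. In other words, $b$ is the only element of the coset $b\langle c_j\rangle$ that forms a slow pair with $a$. For given $j$, at most one element of each coset has this property, and each coset has at least $\ell$ elements. The conditional probability of our event is therefore at most $r/\ell=o(1)$. Lemma~\ref{lem:good} completes the proof.
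\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

By Proposition~\ref{prop:sse} with $\delta=1/600$ and Lemma~\ref{lem:top}, there is an absolute constant $\gamma>0$ such that w.h.p.\ $\gamma_\lambda(a,b)\ge\gamma$ whenever $d_\lambda\ge (n!)^{1/200}$. Together with Lemma~\ref{lem:good}, this reduces Theorem~\ref{thm:gap} to the following deterministic statement.

\begin{lemma}\label{lem:lift}
Let $\g$ be a good pair such that $\gamma_{\xi}(\g)\ge\gamma$ for all partitions $\xi$ of $n$ with $d_\xi\ge (n!)^{1/200}$. Then for all $\lambda$,
\[
\gamma_\lambda(\g)\ge\min\Big(10^{-5},\frac{\gamma}{16}\Big)\,\frac{\log d_\lambda}{25\,n\log n}.
\]
\end{lemma}

\begin{proof}
We may assume that $d_\lambda>1$, and hence that $d_\lambda\ge n-1$. Put
\[
s=\Big\lceil\frac{24\,n\log n}{\log d_\lambda}\Big\rceil,\qquad\text{so that}\qquad s\le\frac{25\,n\log n}{\log d_\lambda}\le26n .
\]
Let $\epsilon=\gamma_\lambda(\g)$. We assume that $s\epsilon\le10^{-5}$ and prove that $s\epsilon\ge\gamma/16$.

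Let $v\in V_\lambda$ be a unit vector with $M_\g v=(1-\epsilon)v$, and let $\psi=v^{\otimes s}$. The group $\s$ acts diagonally on $V_\lambda^{\otimes s}$. For $p\in[n]$, define an orthogonal projection of $V_\lambda^{\otimes s}$ by
\[
\Pi_p=\sum_{\omega(t_1)+\dots+\omega(t_s)\ge\log n}\Pi_p^{t_1}\otimes\dots\otimes\Pi_p^{t_s}.
\]

\emph{Step 1: $\|\Pi_p\psi\|^2\ge5/9$ for at least half of the points $p$.} Put $\bar\omega=\sum_t\kappa_\lambda(t)\omega(t)$ and $\phi(p)=\|\omega(J_p)^{1/2}v\|$. By \eqref{eq:schur},
\[
\frac1n\sum_p\|\omega(J_p)^{1/2}w\|^2=\bar\omega\|w\|^2\qquad\text{for all }w\in V_\lambda .
\]
Taking $w=v$ shows that $\phi^2$ has mean $\bar\omega$ on $[n]$. Next, $\phi(g_ip)=\|\omega(J_p)^{1/2}g_i^{-1}v\|$. Taking $w=g_i^{-1}v-v$ and using the triangle inequality, we get
\[
\frac1n\sum_p\big(\phi(g_ip)-\phi(p)\big)^2\le\bar\omega\,\|g_iv-v\|^2 .
\]
Thus $\En_\g(\phi)\le\epsilon\|\phi\|^2$. Since $\g$ is good, the variance of $\phi$ on $[n]$ is at most $20\epsilon\bar\omega$. By Chebyshev's inequality and Lemma~\ref{lem:content}(i), at least half of the points $p$ satisfy
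\[
\phi(p)^2\ge\frac{\bar\omega}2\ge\frac{\log d_\lambda}{6n}.
\]
Fix such a $p$. Let $t_1,\dots,t_s$ be independent with law $t\mapsto\|\Pi_p^tv\|^2$, and let $S=\sum_i\omega(t_i)$. Then $\|\Pi_p\psi\|^2=\p(S\ge\log n)$. We have $\E S=s\phi(p)^2\ge4\log n$. Since $0\le\omega\le\log n$, the variance of $S$ is at most $(\E S)\log n\le(\E S)^2/4$. Hence $\p(S<\frac14\E S)\le4/9$, as required.

\medskip
\emph{Step 2: $\|J_p\Pi_p\psi\|^2\le n^{5/4}$ for every $p$.} Here $J_p=\sum_{q\ne p}(p\,q)^{\otimes s}$ acts through the diagonal action. Let $X=\Pi_pJ_p^2\Pi_p\ge0$. Then
\[
X=(n-1)\Pi_p+\sum_\tau X_\tau,\qquad X_\tau=\Pi_p\,\tau^{\otimes s}\,\Pi_p ,
\]
where $\tau$ runs over the $3$-cycles $(p\,q)(p\,q')$ with $q,q'\ne p$ distinct. Let $u_1,\dots,u_s$ be independent with law $\mu_\g^{*L_3}$, and let $U=u_1\otimes\dots\otimes u_s$.

The operator $U^{-1}X_\tau U$ has norm at most $1$. It depends only on the $s$ triples $u_i^{-1}(p,q,q')$. By \eqref{eq:tuples}, replacing the $u_i$ by independent uniform permutations changes its expectation by at most $sn^{-10}$ in norm. For a uniform $u$, Schur's lemma and \eqref{eq:three} give
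\[
\E\big(u^{-1}\Pi_p^t\,\tau\,\Pi_p^{t'}u\big)=\mathbf 1_{t=t'}\,\kappa_\lambda(t)\theta(t)\,\mathrm{Id}.
\]
So for uniform $u_i$, the expectation of $U^{-1}X_\tau U$ is the scalar
\[
\sum_{\omega(t_1)+\dots+\omega(t_s)\ge\log n}\ \prod_{i=1}^s\kappa_\lambda(t_i)\theta(t_i).
\]
Its absolute value is at most $1/n$, because $|\theta|\le e^{-\omega}$. Consequently, for the original $u_i$,
\[
\|\E(U^{-1}XU)\|\le n+n^2\big(n^{-1}+sn^{-10}\big)\le3n .
\]
Finally, $\E(U)\psi=(1-\epsilon)^{sL_3}\psi$. Lemma~\ref{lem:dom} and $s\epsilon\le10^{-5}$ yield
\[
\|J_p\Pi_p\psi\|^2=\langle\psi,X\psi\rangle\le3n\,e^{4s\epsilon L_3}\le n^{5/4}.
\]

\medskip
\emph{Step 3: conclusion.} Let $Q_p$ be the spectral projection of $J_p$ on $V_\lambda^{\otimes s}$ for the interval $[-n^{3/4},n^{3/4}]$. By Step 2, $\|(1-Q_p)\Pi_p\psi\|\le n^{-1/8}$. For the points $p$ of Step 1 it follows that
\[
\|Q_p\psi\|\ge\langle\psi,Q_p\Pi_p\psi\rangle\ge\|\Pi_p\psi\|^2-n^{-1/8}\ge\tfrac12 .
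\]
Let $\psi=\sum_\xi\psi_\xi$ be the decomposition of $\psi$ into isotypic components. Applying \eqref{eq:schur} in each component, we obtain
\[
\sum_\xi\|\psi_\xi\|^2\,\kappa_\xi([-n^{3/4},n^{3/4}])=\frac1n\sum_p\|Q_p\psi\|^2\ge\frac18 .
\]
So the partitions $\xi$ with $\kappa_\xi([-n^{3/4},n^{3/4}])\ge1/16$ carry at least $1/16$ of the mass of $\psi$. By Lemma~\ref{lem:content}(ii), they have $d_\xi\ge (n!)^{1/200}$. Hence $\En_\g(\psi)\ge\gamma/16$.

On the other hand, $1-x^s\le s(1-x)$ for $x\in[-1,1]$, so
\[
\En_\g(\psi)=\frac14\sum_{i=1}^2\big(1-\langle v,g_iv\rangle^s\big)\le s\,\En_\g(v)=s\epsilon .
\]
This proves that $s\epsilon\ge\gamma/16$.
\end{proof}

It remains to pass from uniform to invariant permutations.

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
Larsen and Shalev \cite{LaS} proved that the irreducible characters satisfy $|\chi_\lambda(\sigma)|\le d_\lambda^{1-\delta/2+o(1)}$, uniformly over all $\lambda$ and all $\sigma$ with $\#_1\,\sigma\le n^{1-\delta}$. Let $k=\lfloor2/\delta\rfloor+1$, so that $k\delta>2$, and put
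\[
a'=\sigma_n^1\cdots\sigma_n^k,\qquad b'=\sigma_n^{k+1}\cdots\sigma_n^{2k}.
\]
Condition on cycle types that satisfy the bound on fixed points. The factors are then independent and uniform in their conjugacy classes. Let $\Delta$ be the total variation distance between the law of $a'$ and the uniform law on the coset of $\A$ that supports it. The upper bound lemma of Diaconis and Shahshahani \cite{DS} and \eqref{eq:zeta} give
\[
\Delta^2\le\sum_{d_\lambda>1}d_\lambda^2\prod_{\ell=1}^k\frac{\chi_\lambda(\sigma_n^\ell)^2}{d_\lambda^2}\le\sum_{d_\lambda>1}d_\lambda^{\,2-k\delta+o(1)}\to0 .
\]
The same holds for $b'$. So $(a',b')$ is within $o(1)$ of a uniform pair conditioned on its signs, which is an event of probability $1/4$. Therefore Theorem~\ref{thm:gap} holds for $(a',b')$. Both $\|a'v-v\|$ and $\|b'v-v\|$ are at most $k\max_\ell\|\sigma_n^\ell v-v\|$. Thus $\sigma_n^1,\dots,\sigma_n^m$ satisfy \eqref{eq:kazhdan} with $c/k^2$ in place of $c$, and the argument following \eqref{eq:kazhdan} applies.
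\end{proof}

\section{Further discussion}\label{sec:disc}

We end with some comments on which parts of the results are optimal.
\begin{itemize}
\item The order $n\log n$ in Theorem~\ref{thm:main} cannot be improved. A ball of radius $L$ in the Cayley graph has at most $2\cdot3^L$ elements. For $L\le(1-\varepsilon)n\log n/\log3$ it therefore covers a vanishing proportion of $\A$, so both the diameter and the mixing time exceed such an $L$. We do not determine the leading constants, nor whether the walk has a cutoff.

\item The dependence of $m$ on $\delta$ in Corollary~\ref{cor:inv} is optimal up to a constant factor. Suppose that each $\sigma_n^\ell$ has $\lfloor n^{1-\delta}\rfloor$ fixed points and that $m<1/\delta$. The sets of fixed points are then independent uniform subsets. Their intersection has expected size of order $n^{1-m\delta}\to\infty$, and its variance is at most its mean. So w.h.p.\ the generated group fixes a point.

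\item It is an open question whether two random elements of $\A$ give an expander, that is, whether $\gamma_\lambda(a,b)\ge c$ for all $\lambda$ with $d_\lambda>1$; see \cite[Problem 2.28]{Lub} and \cite[Question 4.3]{PP}. We do not settle it. Theorem~\ref{thm:gap} gives a constant gap for $d_\lambda\ge (n!)^\delta$, and \cite{Cas} gives one for $d_\lambda\le\exp(n^{1/21})$. In between, our bound decays; for $\lambda=(n/2,n/2)$ it is of order $1/\log n$. The loss is the order $s$ of the tensor power in Lemma~\ref{lem:lift}. Since $V_\lambda^{\otimes s}$ has dimension $d_\lambda^s$, a smaller order of magnitude for $s$ cannot reach the dimensions covered by Lemma~\ref{lem:top}. This loss does not affect the mixing time, because the weight of $V_\lambda$ in the Fourier inversion formula is only a power of $d_\lambda$.
\end{itemize}

\end{document}
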